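\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\1}{\mathbf 1}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\ep}{\varepsilon}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\jp}[1]{\langle #1\rangle}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
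\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{On weak universality of the hyperbolic $\Phi^4_3$ model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.} We consider weakly nonlinear wave equations on the three-dimensional torus, with a general even polynomial potential and with data in thermal equilibrium. Under a criticality and a positivity condition, the solutions converge for all times to the invariant flow of the renormalized cubic wave equation. The limit depends on the potential through one coupling constant only. In three dimensions, such results were known for fractional equations whose dispersion is stronger than that of the wave equation.

\section{Introduction}

This paper concerns the behaviour as $N\to\infty$ of the equation
\begin{equation}\label{eq}
\partial_t^2u+(1-\Delta)u+\Pi_N\Big[N^{3/2}V'\big(N^{-1/2}\Pi_Nu\big)+\beta_N\Pi_Nu\Big]=0,\qquad t\in\R,\ x\in\T^3 .
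\end{equation}
Here $V$ is an even polynomial, $\Pi_N$ is a smooth cut-off at frequency $N$, $\beta_N$ is a constant, and the initial data follow the Gibbs measure. After the change of variables $u=N^{1/2}w(Nt,Nx)$, the equation describes a medium of size $N$ with unit microscopic length and with the weak anharmonic potential $V/N$. Weak universality is the prediction that, at criticality, all these media are governed at large scales by one renormalized cubic equation, the hyperbolic $\Phi^4_3$ model.

For parabolic equations this principle is well established. It was proved for KPZ by Hairer and Quastel \cite{HQ}, and for the parabolic $\Phi^4_3$ model by Hairer and Xu \cite{HX} and by Furlan and Gubinelli \cite{FG}. For waves in two dimensions we refer to Gubinelli, Koch and Oh \cite{GKO}, to Oh and Thomann \cite{OT}, and to Sun, Tzvetkov and Xu \cite{STX}, whose formulation we follow. In three dimensions, Liu, Tzvetkov and Wang \cite{LTW} treat the equation in which $1-\Delta$ is replaced by $(1-\Delta)^\alpha$ with $\alpha>1$. The recent work of Liu \cite{Liu} also concerns the fractional model.

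For the wave equation itself, even the cubic case is a deep result of Bringmann, Deng, Nahmod and Yue \cite{BDNY}: the renormalized cubic equation on $\T^3$ is almost surely globally well-posed for its Gibbs measure, and preserves it. To see what separates \eqref{eq} from that equation, put $\phi=\Pi_Nu$ and expand in Wick powers:
\begin{equation}\label{expansion}
N^{3/2}V'(N^{-1/2}\phi)=2a_{1,N}N\phi+4a_{2,N}\wick{\phi^3}+6a_{3,N}N^{-1}\wick{\phi^5}+\cdots .
\end{equation}
Despite their small coefficients, the higher powers raise three difficulties.

\smallskip\noindent
$(\mathfrak a)$ They do not vanish at fixed time. If $\phi$ is a Gaussian free wave, each Fourier coefficient of $N^{-1}\wick{\phi^5}$ has a variance of order one. The variance becomes $O(1/N)$ only after testing in time as well. This cancellation has to be established along the nonlinear flow.

\smallskip\noindent
$(\mathfrak b)$ At frequency $N$ they are as large as the cubic term. They are therefore not a small perturbation of the cubic equation in the spaces where its remainder is solved for.

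\smallskip\noindent
$(\mathfrak c)$ Under the free field, the energy $N^{-1}\int\wick{\phi^6}$ has a variance of order $N$. So the Gibbs measures of two potentials cannot be compared directly through their densities.

\smallskip
We overcome these difficulties and prove weak universality for \eqref{eq}.

\section{Main result}

\subsection{Setting and notations}
The torus $\T^3=(\R/2\pi\mathbb Z)^3$ carries its normalized measure, and $e_q(x)=e^{iq\cdot x}$. We put $\om=(1-\Delta)^{1/2}$ and $S(t)=\sin(t\om)/\om$. Fix a smooth radial $\rho:\R^3\to[0,1]$, equal to $1$ for $|\xi|\le1$ and supported in $|\xi|<2$, and let $\Pi_\La=\rho(D/\La)$. For dyadic $K$ let $P_1=\Pi_1$, $P_K=\Pi_K-\Pi_{K/2}$, and $\|f\|_{C^s}=\sup_KK^s\|P_Kf\|_\infty$. We write $C_\La$ for the operator $\Pi_\La^2\om^{-2}$ and for its kernel. By Poisson summation, $C_N(0)=\sigma N+O(1)$ with $\sigma=\int\rho^2|\xi|^{-2}d\xi$.

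Let $V$ be even of degree $2m\ge4$. With $\zeta$ a standard normal variable, write $\E V(z+\sqrt\sigma\zeta)=\sum_ja_jz^{2j}$. We assume
\begin{equation}\label{hyp}
a_1=0,\qquad\sum_{j=2}^ma_jz^{2j-4}>0\quad\text{for all }z\in\R .
\end{equation}
These are criticality and positivity conditions of the type used in \cite{STX}. The coefficients $a_{j,N}=a_j+O(1/N)$ in \eqref{expansion} are defined in the same way, with $C_N(0)/N$ in place of $\sigma$.

For an even polynomial $Q(z)=\sum_{i\ge4}q_iz^i/i!$ we set
\begin{equation}\label{defb}
b(\La,Q)=\sum_{i\ge3}\frac{q_{i+1}^2+q_{i+2}q_i}{i!}\int_{\T^3}C_\La(x)^i\,dx .
\end{equation}
Let $Q_N(z)=\sum_{j\ge2}a_{j,N}N^{2-j}z^{2j}$, and choose in \eqref{eq}
\[
\beta_N=b(N,Q_N)-2Na_{1,N}=96a_2^2\int C_N^3+O(1)=O(\log N).
\]
With $v=\partial_tu$, the Hamiltonian is then, up to a constant,
\[
H_N=\frac12\int\big(v^2+(\om u)^2\big)+\int U_N(\Pi_Nu),\qquad U_N(\phi)=\wick{Q_N(\phi)}+\tfrac12b(N,Q_N)\phi^2 ,
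\]
where Wick powers are Hermite polynomials of variance $C_N(0)$. The Gibbs measure $\mu_N$ has density proportional to $\exp(-\int U_N(\Pi_Nu))$ with respect to the product of the free field and white noise. The modes $|k|\ge2N$ evolve linearly and will be ignored. The others solve a Hamiltonian ODE, so the flow $\Psi^N_t$ is global and preserves $\mu_N$. Finally, fix $\ep_0>0$ and let $\mathcal H=H^{-1/2-\ep_0}\times H^{-3/2-\ep_0}$.

\subsection{Main result}

\begin{theorem}\label{main}
Assume \eqref{hyp}. There are a probability measure $\mu$ on $\mathcal H$ and measurable maps $\Psi_t:\mathcal H\to\mathcal H$, $t\in\R$, which depend on $V$ only through $a_2$, with the following properties.

\smallskip\noindent
$(i)$ The marginals of $\mu_N$ and $\mu$ on the modes $|k|\le N^{3/5}$ are at total variation distance $O(N^{-1/11})$. The image of $\mu_N$ under $\Pi_N$ converges weakly to $\mu$.

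\smallskip\noindent
$(ii)$ Each $\Psi_t$ preserves $\mu$, and $\Psi_{t+s}=\Psi_t\circ\Psi_s$ $\mu$-almost surely. Let $X_N$ and $X$ have laws $\mu_N$ and $\mu$, with $\Pi_NX_N\to X$ in probability. Then for every $t\in\R$,
\[
\Pi_N\Psi_t^N(X_N)\longrightarrow\Psi_t(X)\qquad\text{in probability in }\mathcal H .
\]
The first components converge in probability in $C([-T,T];H^{-1/2-\ep_0})$ for every $T>0$.
\end{theorem}

Couplings as in $(ii)$ exist by $(i)$. The theorem includes $V(z)=a_2(z^4-6\sigma z^2)$, for which \eqref{eq} is the truncated hyperbolic $\Phi^4_3$ equation
\begin{equation}\label{cubic}
\partial_t^2u+(1-\Delta)u+\Pi_N\Big[4a_2\wick{(\Pi_Nu)^3}+96a_2^2\Big(\int C_N^3\Big)\Pi_Nu\Big]=0 .
\end{equation}
So \eqref{eq} and \eqref{cubic} have the same limit, as a function of the initial data. The higher powers affect only the bounded part of $\beta_N$.

\begin{remark}
By the hyperbolic $\Phi^4_3$ flow we mean the limit of \eqref{cubic}. Its existence is part of the proof, which does not use \cite{BDNY}. That paper works with a sharp Fourier truncation, and we do not compare the two regularizations.
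\end{remark}

\begin{remark}
We do not expand the solution. We prove instead that the linearized flow grows by at most a small power of $N$, and that two flows with this property are close if their Gibbs measures are close on low modes. The link is the classical KMS identity \cite{GV}. Playing a growth rate $\log N$ against a polynomial error goes back to Yudovich \cite{Yu}, and the use of invariance as an a priori bound to Bourgain \cite{Bo}.

The static part uses the shift of Barashkov and Gubinelli \cite{BG}, Marton's conditioning argument \cite{Ma} and Polchinski's equation \cite{Po}. We also use paracontrolled expansions \cite{GIP,BDNY}, a normal form in the spirit of \cite{Sh}, and a version of the Gaussian tensor estimates of \cite{HP,DNY}.
\end{remark}

Section \ref{sec:cov} gathers Gaussian estimates, and Section \ref{sec:static} proves $(i)$. Section \ref{sec:force} deals with difficulty $(\mathfrak a)$. Section \ref{sec:lin} bounds the linearized flow, and Section \ref{sec:comp} proves $(ii)$.

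\subsection{Covariance bounds}\label{sec:cov}
We write $X\prec A$, \emph{at scale} $R$, if $\mathbb P(|X|>R^\ep A)\lesssim_{\ep,B}R^{-B}$ for all $\ep,B>0$. For deterministic $X$ this means $|X|\lesssim_\ep R^\ep A$. The symbol $O_E(A)$ denotes a term whose norm in the space $E$ is $\prec A$.

By hypercontractivity, a Gaussian polynomial of bounded degree is $\prec$ its $L^2(\Omega)$ norm. Our estimates depend on parameters such as points, times, modes and endpoints of intervals. These range over sets of polynomial size, and the dependence is H\"older with a polynomial constant. By a net argument the estimates hold for all parameters simultaneously, and we shall not repeat this. For functions with frequencies at most $R^C$ and $s>0$, Littlewood--Paley decomposition gives
\begin{equation}\label{prod}
\|fg\|_{H^{-s}}\prec\|f\|_{C^{-s}}\|g\|_{H^s},\qquad\|fg\|_{C^{-s}}\prec\|f\|_{C^{-s}}\|g\|_{C^s}.
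\end{equation}

A \emph{cut-off at scale} $J$ is a product $\chi$ of boundedly many $\Pi_\La$, the smallest $\La$ being comparable to $J$. A \emph{Gaussian wave} at scale $J$ is the image under $\chi$ of the linear wave whose data are the free field and white noise. Covariances of Gaussian waves are kernels $G(t,x)$ of operators $\chi\cos(t\om)\om^{-2}$.

Let $|t|\le2$. The kernel of $S(t)$ is $c\,t^{-1}\delta(|x|-|t|)$ plus a bounded function supported in $|x|\le|t|$. That of $\om^{-2}$ is $c/|x|+O(1)$, with the same $c$. Since $\cos(t\om)\om^{-2}=\om^{-2}-\int_0^tS$, mollification gives
\begin{equation}\label{G}
|G(t,x)|\lesssim(|t|+|x|+J^{-1})^{-1}.
\end{equation}
Likewise, with $\tau=|t|+J^{-1}$, the kernel of $\chi S(t)$ is dominated by $\tau\nu$, where
\begin{equation}\label{nu}
\nu(\T^3)\lesssim1,\qquad\nu(B(y,r))\lesssim(r/\tau)^2 .
\end{equation}
By stationary phase, the kernel of $P_Ke^{it\om}\om^{-1}$, or of the same operator with another smooth dyadic multiplier, is
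\begin{equation}\label{cone}
O_B\big(K^2\jp{Kt}^{-1}\jp{K(|t|-|x|)}^{-B}\big).
\end{equation}
We also use the Strichartz estimates \cite{KT}
\begin{equation}\label{stri}
\|e^{it\om}P_Kf\|_{L^p([-2,2];L^r)}\lesssim K^{1-2/r}\|f\|_2,\qquad\tfrac1p+\tfrac1r=\tfrac12 ,
\end{equation}
with a loss $K^\ep$ when $r=\infty$.

Call \emph{$K$-block} a field $\cK(c_i\wick{\ga^i})$. Here $\ga$ is a Gaussian wave at a scale $\La\gtrsim K$, taken at a fixed time, and $c_i=K^{-\min(i,3)/2}\La^{-(i-3)_+/2}$. The operator $\cK$ is a convolution with kernel $O(K^3\jp{Kx}^{-10})$.

\begin{lemma}\label{block}
Let $X$ be a $K$-block, or a product of two $K$-blocks built on jointly stationary Gaussian fields whose cross-covariance obeys \eqref{G} at the smaller scale. Let $X_f$ be its component in the Wiener chaos of order $f\ge1$. Then
\[
\|\Pi_p(e_qX_f)\|_\infty\prec(p/K)^{\min(f,3)/2}\qquad\text{for }p,|q|\lesssim K .
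\]
\end{lemma}

\begin{proof}
Suppose first that the kernels are $O(K^3)$ and supported in balls of radius $1/K$, with centres $z_1,z_2$. By \eqref{G} each block has variance $\prec1$, and hence so does $X_f$.

If the degrees are $i,i'$, then $X_f$ comes from $j=(i+i'-f)/2$ contractions between the blocks. After integration these contribute $\prec K^{\min(j,3)}\min(\La,\La')^{(j-3)_+}$. For $|x|\ge10(|z_1|+|z_2|+1/K)$, each of the other $f$ lines in $\E X_f(x)X_f(0)$ is $O(1/|x|)$. Since $c_i\lesssim K^{-(i-j)/2}c_j$, this covariance is $\prec(K|x|)^{-f}$. For all $x$ it is therefore
\[
\prec(\jp{Kz_1}+\jp{Kz_2})^3\jp{Kx}^{-\min(f,3)}.
\]
Integrate against the kernel of $\Pi_p^2$. General kernels are sums of such pieces with weights $\jp{Kz}^{-10}$.
\end{proof}

For an interval $I$ of length $\ell\le2$ and $\varsigma\in\R$, define
\[
\cA_Kf=\int_Ie^{i\varsigma t}e^{\pm it\om}P_Kf(t)\,dt,\qquad\cA_K:L^2(I\times\T^3)\to H^{-1/2}.
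\]
Let $\ga$ be a Gaussian wave at scale $J\gtrsim K$, and put $\alpha_j(K)^2=\sup_{\|f\|=1}\E\|\cA_K(\wick{\ga^j}f)\|^2$.

\begin{lemma}\label{alpha}
One has $\alpha_0\lesssim(\ell/K)^{1/2}$, $\alpha_1\lesssim\ell^{1/2}$, $\alpha_2\prec1$, and $\alpha_j\prec K^{1/2}J^{(j-3)/2}$ for $j\ge3$. If $f$ is restricted to spatial frequencies $\gtrsim p$, then $\alpha_1\prec p^{-1/2}$. If both factors of $\wick{\ga^2}$ are localized at frequency $J\gg K$, then $\alpha_2\lesssim(K/J)^{1/2}$.
\end{lemma}

\begin{proof}
The bound on $\alpha_0$ is the Cauchy--Schwarz inequality. For $j\ge1$, the quadratic form in $f$ is a convolution with the product of the kernel \eqref{cone} and $j!\,G^j$. Its $L^1$ norm over $|t|\le\ell$ gives the next three bounds.

For the last two, a volume computation in bipolar coordinates shows that
\[
\#\{k:\jp k\in[n,n+1],\ \jp{k-q}\in[n',n'+1]\}\lesssim nn'/\jp q .
\]
Also $\sum_n\sup_{\tau\in[n,n+1]}|\hat f(\tau,q)|^2\lesssim\int|\hat f(\tau,q)|^2d\tau$, since $f$ has bounded support in time. Thus $\alpha_1^2$ is bounded by the supremum over $|q|\gtrsim p$ of $\sum K^{-1}\jp{k-q}^{-2}$, where $|k|\sim K$ and $\jp k\pm\jp{k-q}$ lies in a given unit interval. This is $O(p^{-1}\log J)$.

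The same count shows that the spectral measure of the localized square gives mass $O(1/(J\jp q))$ to the mode $q$ and a unit interval of time frequencies. Hence $\alpha_2^2\lesssim\sup_q\sum_{|k|\sim K}(KJ\jp{k-q})^{-1}\lesssim K/J$.
\end{proof}

To pass to operator norms, write multiplication by $\ga$ on $L^2(\Omega)$ as $\ga^++\ga^-$, where $\ga^+$ raises the chaos order and $\ga^-=(\ga^+)^*$.

\begin{lemma}\label{fock}
Let $X$ be a random operator on a space of dimension at most $R^C$, which is a Gaussian polynomial of bounded degree. Suppose that multiplication by $X$ has norm $O_n(A)$ on vectors of chaos order at most $n$, for each $n$. Then $\|X\|\prec A$. In particular,
\[
\|\cA_K\wick{\ga^n}\cA_L^*\|\prec\max_{i+j=n}\alpha_i(K)\alpha_j(L).
\]
\end{lemma}

\begin{proof}
One has $\E\operatorname{tr}(X^*X)^p\lesssim_pR^CA^{2p}$ for every $p$, which gives the first claim. Next, $\wick{\ga^n}=\sum_i\binom ni(\ga^+)^i(\ga^-)^{n-i}$. On a fixed chaos, $\cA_K(\ga^+)^i$ is obtained from its action on deterministic functions by tensoring with the identity and symmetrizing. So its norm is $O(\alpha_i(K))$. Taking adjoints bounds $(\ga^-)^j\cA_L^*$.
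\end{proof}

\section{The Gibbs measures: proof of Theorem \ref{main}, part $(i)$}\label{sec:static}

\subsection{Decomposed fields}
A \emph{model} is a pair $(\La,Q)$ such that, for some $n\in[\La,\infty]$ and with fixed implicit constants,
\[
|q_i|\lesssim n^{2-i/2},\qquad Q(z)\gtrsim z^4+n^{2-m}z^{2m}.
\]
Its potential is $U=\wick Q+\frac12b(\La,Q)\phi^2$. Its measure is the law of $(\phi,\dot\phi)=\Pi_\La(u,v)$ under the corresponding Gibbs measure. By \eqref{hyp}, $(\La,Q_N)$ is a model for $\La\le N$ and $N$ large, with $n=N$. By \eqref{G}, the term of index $i\ge4$ in \eqref{defb} is $O((\La/n)^{i-3})$, so $|b|\lesssim\log(2\La)$.

We write $\cN=\wick{Q'}$, $\cV=\wick{Q''}$ and $\cT=\wick{Q'''}$. We put $\cN_K(\phi)=\cN(\Pi_K\phi)$, and similarly for $\cV_K$ and $\cT_K$. Wick ordering always refers to the variance that the argument has under the free field.

Let $g_{[\tau]}$, $0\le\tau\le1$, be a Brownian motion with covariance $\tau C_\La$. Let $g=g_{[1]}$, let $\dot g$ be the image under $\Pi_\La$ of an independent white noise, and set
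\[
Y=\int_0^1C_\La\cN(g_{[\tau]})\,d\tau .
\]
The Wick ordering here uses the variance $\tau C_\La(0)$, so $\cN(g_{[\tau]})$ is a martingale.

\begin{definition}
A \emph{decomposed field} at scale $\La$ is a pair $(\phi,\dot\phi)=(g-Y+r,\dot g+\dot r)$, where $(r,\dot r)$ has frequencies $\lesssim\La$ and $\|(r,\dot r)\|_{H^1\times L^2}\prec1$. We allow one more operator $\Pi_K$, $K\ge\La/2$, to be applied to all terms without changing the notation. The linear wave with these data is denoted
\[
\phi^\lin(t)=g(t)+h(t),\qquad h(t)=r(t)-\cos(t\om)Y .
\]
\end{definition}

Estimates for decomposed fields will hold on an event depending only on the Gaussian data. They are uniform in $(r,\dot r)$, up to a power of its norm.

The Fourier coefficients of $\cN_K(g)$ have variance $\prec1$. This fact, Lemma \ref{block}, \eqref{stri} and Bernstein's inequality give, for $J,K\lesssim\La$ and $|t|,|t'|\le2$,
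\begin{gather}
\|\Pi_Kg(t)\|_\infty+\|\Pi_Kh(t)\|_\infty+\|\Pi_Ke^{it'\om}\om^{-1}\cN_J(g(t))\|_\infty\prec K^{1/2},\label{b1}\\
\|\cos(t\om)Y\|_{C^{1/2}}+\|h(t)\|_{H^{1/2}\cap L^6}+K^{1/2}\|P_Kh(t)\|_3+\|h\|_{L^2_tL^\infty}\prec1,\label{b2}\\
\|\cN_K(g(t))\|_{C^{-3/2}}+\|\cV_K(g(t))\|_{C^{-1}}+\|\cT_K(g(t))\|_{C^{-1/2}}\prec1.\label{b3}
\end{gather}
The bounds \eqref{b3} persist after multiplication by $e_q$. On arguments of size $\prec K^{1/2}$, the polynomial $\wick{Q^{(l)}}$ at scale $K$ is $\prec K^{2-l/2}$. We use this freely to bound Taylor remainders.

\begin{lemma}\label{force}
Let $\phi$ be decomposed at scale $\La$. Let $K\lesssim\La$, let $\theta\ge0$ be small, and put $\ell=K^{-1+\theta}$. Let $\cK$ be a convolution with Fourier support in $|k|\lesssim K$ and kernel $O(K^{3+\theta}\jp{x/\ell}^{-10})$.

\smallskip\noindent
$(1)$ For $|q|\lesssim K$ and $|t|\le2$, one has $\|e_q\cN_K(\phi^\lin(t))\|_{H^{-1}}\prec K^{1/2}$. This holds for any even polynomial $Q$ with $|q_i|\lesssim K^{2-i/2}$ and no terms of degree below four.

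\smallskip\noindent
$(2)$ One has $\cK\cN(\phi)=\cK\cN(g)+(\Pi_Kh)\cK\cV(g)+O_{L^2}(K^{1/2+C\theta})$ and $\|\cN(\phi)-\cN(g)\|_{H^{-1}}\prec1$.

\smallskip\noindent
$(3)$ For $|t|\le\ell$,
\[
\cV_K(\phi^\lin(t))\,\cK\cN(\phi)=\beta\,\Pi_K\phi+O_{H^{-1}}(K^{3/2+C\theta}),
\]
where $\beta=\E\big[\cV_K(g(t))\,\cK\cV(g)+\cT_K(g(t))\,\cK\cN(g)\big]$.
\end{lemma}

\begin{proof}
$(1)$ Write $\cN_K(g+h)=\cN_K(g)+\cV_K(g)\Pi_Kh+O_{L^2}(K^{1/2})$. Then use \eqref{b3}, the bound $\|e_q\cV_K(g)\|_{C^{-1/2}}\prec K^{1/2}$, and \eqref{prod}.

$(2)$ Since $h\in L^6$,
\[
\cN(\phi)=\cN(g)+\cV(g)h+\tfrac12\cT(g)h^2+O_{L^2}(1).
\]
The third term is $O_{H^{-1/2}}(1)$, because $\|h^2\|_{H^{1/2}}\prec1$. The commutator $[\cK,\Pi_Kh]\cV(g)$ involves only frequencies $\lesssim K$ of $\cV(g)$, which are $O_{L^\infty}(K)$. It is $O_{L^2}(K^{1/2+C\theta})$, since $\|h(\cdot+y)-h\|_2\prec|y|^{1/2}$.

There remain the terms $\cK(\Pi_{CJ}\cV(g)\cdot P_Jh)$ with $J\gtrsim K$. The contribution of $r$ is $O_{L^2}(K^{C\theta})$. The field $\Pi_{CJ}\cV(g)\cdot P_JY$ is $J^{1/2}$ times an average of sums of products of two $J$-blocks. It is odd, hence centred. By Lemma \ref{block}, its part with frequencies $\lesssim K$ is $\prec K^{1/2}$. This proves the first claim. The second follows by taking $\cK=P_K$ and $\theta=0$.

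$(3)$ We omit factors $K^{C\theta}$. Since $\|\Pi_K(h(t)-h)\|_2\prec K^{-1/2}$,
\[
\cV_K(\phi^\lin(t))=\cV_K(g(t))+\cT_K(g(t))\Pi_Kh+O_{L^2}(1).
\]
The left side is $O_{L^\infty}(K)$, and the two main terms in $(2)$ are $O_{L^\infty}(K^{3/2})$. So the product equals
\[
\cV_K(g(t))\cK\cN(g)+(\Pi_Kh)\big[\cV_K(g(t))\cK\cV(g)+\cT_K(g(t))\cK\cN(g)\big]+O_{L^2}(K^{3/2}).
\]
By Lemma \ref{block} the bracket is $\beta+O_{C^{-1/2}}(K^{3/2})$, and \eqref{prod} applies. By the same lemma, the chaoses of order at least three in the first term are $O_{H^{-1}}(K^{3/2})$. Its first chaos is
\[
\E[\cT_K(g(t))\cK\cN(g)]\,\Pi_Kg(t,x)+\int\cK(x-y)\,\E[\cV_K(g)(t,x)\cV(g)(0,y)]\,g(y)\,dy .
\]
The two coefficients have total mass $\beta$ and absolute mass $O(K^2)$. The kernel is localized at distance $\ell$ and has frequencies $\lesssim K$. Hence this chaos differs from $\beta\Pi_Kg$ by $O_{H^{-1}}(K^2\ell K^{1/2})$.
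\end{proof}

\begin{lemma}\label{grad}
Let $X$ be a polynomial of bounded degree in $(\phi,\dot\phi)$. If $\|\nabla X\|_{H^{-1}\times L^2}\prec A$ on decomposed fields, then $X-\E X(g-Y,\dot g)\prec A$ on decomposed fields.
\end{lemma}

\begin{proof}
Removing $(r,\dot r)$ costs $\prec A$. The Malliavin derivative of $Y$ maps the Cameron--Martin space into $H^1$ with norm $\prec1$, by \eqref{b3} and \eqref{prod}. The Gaussian Poincar\'e inequality then bounds the variance of $X(g-Y,\dot g)$, and hypercontractivity concludes.
\end{proof}

\subsection{Typical fields are decomposed}

\begin{proposition}\label{conc}
Let $(\La,Q)$ be a model, and let $\mathcal G$ be a compact set of values of $(g,\dot g,Y)$ with probability at least $1/2$. Let $E$ be the set of fields which cannot be written as $(g-Y+r,\dot g+\dot r)$ with $(g,\dot g,Y)\in\mathcal G$ and $\|(r,\dot r)\|_{H^1\times L^2}\le\varrho$. If $\varrho\ge\La^\ep$ and $\La\ge\La_0(\ep)$, then $E$ has measure at most $e^{-\varrho^2/10}$.
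\end{proposition}

\begin{proof}
\emph{Step 1: a lower bound.} Put $\psi=g-Y$ and
\begin{align*}
\Theta(r)&=\int\big[U(\psi+r)-U(\psi)-\cN(g)r\big]\\
&=\int Q(r)+\jp{U'(\psi)-\cN(g),r}+\sum_{l=2}^{2m-1}\frac{\jp{U^{(l)}(\psi)-q_l,r^l}}{l!}.
\end{align*}
We claim that $\Theta(r)\ge-\frac14\|r\|_{H^1}^2-\mathcal Z$, with $\mathcal Z$ independent of $r$ and $\E\mathcal Z\lesssim\La^\ep$.

Let $\mathcal E=\|r\|_{H^1}^2+\int Q(r)$. By Lemma \ref{force}(2), \eqref{b2} and \eqref{b3}, the coefficients of $r$, $r^2$, $r^3$ are $\prec1$ in $H^{-1}$, $C^{-1}$, $C^{-1/2}$ respectively. H\"older's inequality gives, for $0<s\le1$,
\[
\|r^l\|_{B^s_{1,\infty}}\lesssim\|r\|_{H^1}^s\Big(\int|r|^p\Big)^{1-s/2},\qquad p=\frac{l-s}{1-s/2}.
\]
So these three terms are $\prec1+\mathcal E^{7/8}$.

For $l\ge4$, the coefficient is $\prec n^{2-l/2}$ in $L^\infty$ and $\prec n^{3/2-l/2}$ in $C^{-1/2}$. It is thus $\prec n^{2-l/2-s}$ in $C^{-s}$ for $s=1/(2m)$. For this $s$ we have $4\le p\le2m$, so $\int|r|^p\lesssim n^{p/2-2}\mathcal E$. The term is therefore $\prec n^{-s/2}\mathcal E$.

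Young's inequality proves the claim outside an event of probability $O(\La^{-B})$. On that event use $U\ge-C\La^2$, which allows a choice of $\mathcal Z$ with polynomially bounded moments.

\emph{Step 2: entropy.} We use F\"ollmer's representation \cite{Le}. The relative entropy of the law of $(g,\dot g)+\int_0^1k_\tau d\tau$, for an adapted drift $k$, is at most $\frac12\E\int\|k_\tau\|^2d\tau$ in the Cameron--Martin norm. Every law of finite entropy is attained with equality, on a suitable filtered space.

Add $\E\int U(\phi)$ to this cost, and substitute $k_\tau=k'_\tau-(C_\La\cN(g_{[\tau]}),0)$. By the martingale property the sum becomes
\[
c+\E\Big[\Theta(r)+\frac12\int_0^1\|k'_\tau\|^2d\tau\Big],\qquad(r,\dot r)=\int_0^1k'_\tau\,d\tau,
\]
with $c$ independent of $k'$. Let $Z$ be the partition function. The choice $k'=0$ gives $-\log Z\le c$. Now condition the Gibbs measure on $E$, whose measure we call $\pi$. For its optimal drift the sum equals $-\log Z-\log\pi$. Since $\|(r,\dot r)\|>\varrho$ on $\mathcal G$, Step 1 gives $\varrho^2/8\le C\La^\ep-\log\pi$.
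\end{proof}

Thus every estimate for decomposed fields holds under the measure of the model. Letting $\varrho$ vary also gives the corresponding moment bounds.

\subsection{Comparison of models}

\begin{proposition}\label{compare}
Let $\E$ and $\E'$ refer to models $(\La,Q)$ and $(\La',Q)$ with $\La\le\La'$. For every bounded function $X$ of the modes $|k|\le\La$ and every $B$,
\begin{equation}\label{close}
|\E'X-\E X|\lesssim_B\La^{-1/3}\E|X|+\La^{-B}\|X\|_\infty .
\end{equation}
For $\La=N^{3/5}$, the same holds for the models $(\La,Q_N)$ and $(\La,a_2z^4)$, with $N^{-1/11}$ in place of $\La^{-1/3}$.
\end{proposition}

\begin{proof}
Let $C'$ and $b'$ be the derivatives of $C_\La$ and $b(\La,Q)$ in $\log\La$. The multiplier $C'$ vanishes on the modes on which $X$ depends. The heat equation for Gaussian measures therefore shows that the derivative of $\E X$ is $\operatorname{Cov}(X,W)$, where
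\[
W=\tfrac12\jp{U'(\phi),C'U'(\phi)}-\tfrac12b'\int\phi^2 .
\]
Indeed, up to a constant, the term containing $U''$ is cancelled by the derivative of the Wick ordering.

Now $\nabla W=U''(\phi)C'U'(\phi)-b'\phi$. Apply Lemma \ref{force}(3) with $K=2\La$, $t=\theta=0$ and $\cK=\La^2C'$. By Wick's formula and \eqref{defb}, $\beta=\La^2b'$. The terms containing $b$ are $O_{L^2}(\La^{-1/2})$. So $\|\nabla W\|_{H^{-1}}\prec\La^{-1/2}$, and by Lemma \ref{grad} $W$ differs from a constant by $\prec\La^{-1/2}$. Hence
\begin{equation}\label{dE}
|\operatorname{Cov}(X,W)|\lesssim\La^{-1/3}\E|X|+\La^{-B}\|X\|_{L^2}.
\end{equation}
Gronwall's lemma, applied first to $|X|$, gives \eqref{close}.

For the second claim we may assume $m>2$. The polynomials $sQ_N+(1-s)a_2z^4$ define models, with $n=Ns^{-1/(m-2)}$. The $s$-derivative of $\E X$ is $\operatorname{Cov}(X,W)$ with $W=-\partial_s\int U$. The coefficients of $Q_N-a_2z^4$ are $O((\La/N)\La^{2-i/2})$, and $\partial_sb=O(\La/N)$. Lemma \ref{force}(1) gives $\|\nabla W\|_{H^{-1}}\prec\La^{3/2}/N=N^{-1/10}$, and we conclude as before.
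\end{proof}

Applied to powers of $\|P_K\phi\|_2$, the bound \eqref{dE} also gives, uniformly over models,
\begin{equation}\label{mom}
\big(\E\|P_K\phi\|_2^p\big)^{1/p}\lesssim_{p,\ep}K^{1/2+\ep}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}$(i)$]
By \eqref{close}, each finite-dimensional marginal of the models $(\La,a_2z^4)$ converges in total variation. By \eqref{mom} the limits define a measure $\mu$ on $\mathcal H$. To compare $\mu_N$ with $\mu$, pass from $(N,Q_N)$ to $(N^{3/5},Q_N)$, then to $(N^{3/5},a_2z^4)$, and then let the cut-off tend to infinity. Weak convergence follows from \eqref{mom}.
\end{proof}

\section{Time averages of the force}\label{sec:force}

In this section and the next, $Q=Q_N$, $b=b(N,Q_N)$, and $\phi=\Pi_Nu$ is the stationary solution. It satisfies
\[
\partial_t^2\phi+\om^2\phi=F,\qquad F=-\Pi_N^2(\cN(\phi)+b\phi).
\]
Let $N^*$ be the smallest dyadic number which is at least $2N$, so that $\Pi_{N^*}\phi=\phi$. Dyadic scales above $N^*$ are to be replaced by $N^*$.

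At each fixed time, $\Pi_\La(\phi,\partial_t\phi)$ is decomposed at scale $\La$ outside an event of probability $O(\La^{-B})$. This follows from Propositions \ref{conc} and \ref{compare}, applied to the model $(\min(2\La,N),Q)$. The Gaussian data may be required to obey any of the estimates proved for them.

\begin{lemma}\label{shell}
Let $V^J=\cV_J-\cV_{J/2}$. There are numbers $c_J(t)=O(J/N+J^{-1/3})$ such that, for a field decomposed at scale $J$ and $|t|\le2$,
\[
\jp{V^J(\phi^\lin(t))-c_J(t),e_q}\prec J^{-1/2}\qquad\text{for }|q|\le J/10 .
\]
\end{lemma}

\begin{proof}
We apply Lemma \ref{grad}. We must bound $\Pi_J(e_q\cT_J)-\Pi_{J/2}(e_q\cT_{J/2})$ in $H^{-1}$. The part which is linear in the field has frequencies $\gtrsim J$ and is $O_{L^2}(J^{1/2})$. The rest is $J^{-1}$ times expressions covered by Lemma \ref{force}(1). Both parts are $O_{H^{-1}}(J^{-1/2})$.

It remains to bound $c_J(t)=\E V^J(g(t)-\cos(t\om)Y)$, which does not depend on $x$. Expand in $Y$. The term of order zero vanishes. Taking absolute values of Fourier coefficients, the term of order one is
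\[
\lesssim\sum_{i\ge3}|q_{i+3}q_{i+1}|\int C_{4J}^{i+1}\lesssim J/N .
\]
At order two, the part containing $q_4$ is $\prec J^{-1}$. The rest is $\prec J^{-1/2}$, since $Y^2\in C^{1/2}$ and $\|\wick{Q^{(4)}}-q_4\|_{C^{-1/2}}\prec J^{-1/2}$. The Taylor remainder is $\prec J^{-1/2}$.
\end{proof}

Summing over $J$ and using \eqref{mom}, we get $\E U_N''(\phi)\lesssim\log N$. Since $\partial_tv=-\partial_uH_N$, integration by parts gives
\begin{equation}\label{acc}
\E|\partial_t\hat v(k)|^2\lesssim\jp k^2+\log N .
\end{equation}
Let $\La\ge(\log N)^c$ for a fixed $c>0$. Decompose $\Pi_\La(\phi,\partial_t\phi)$ at the points of a time grid whose mesh is a large negative power of $\La$. By \eqref{acc} and Markov's inequality, the variation between grid points can be absorbed in $(r,\dot r)$. Hence, \emph{outside an event of probability $O(\La^{-B})$, the field is decomposed at all times $s\in[0,1]$.} We denote by $\phi^s(t)$ the linear wave with the same data as $\phi$ at time $s$, and its decomposition by $g^s(t)+h^s(t)$.

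Fix $\theta>0$, small in terms of $m$, and put $\delta=\theta/5$. The variable $Z=\partial_t\phi+i\om\phi$ solves $\partial_tZ=i\om Z+F$, and $\phi=\om^{-1}\operatorname{Im}Z$.

\begin{proposition}\label{average}
There are constants $b_K=O(\log 2K)$, with $b_{N^*}=b$, such that the following holds. Put $F_K=-\Pi_N^2(\cN_K(\phi)+b_K\Pi_K\phi)$, and let $K_0\ge(\log N)^c$. Outside an event of probability $O(K_0^{-B})$, for all dyadic $K\ge K_0$ and $t\in[0,1]$,
\[
y_K(t):=\int_0^te^{i(t-s)\om}(F_K-F_{K/2})(s)\,ds=z_K(t)+\int_0^te^{i(t-s)\om}f_K(s)\,ds .
\]
Here $z_K$ and $f_K$ have frequencies $\lesssim K$, $z_K(0)=0$, and for $|t'|\le1$,
\[
\|f_K(t)\|_{H^{-3/2}}\le K^{-\delta},\qquad\|z_K(t)\|_{H^{-1}}\le K^{-1/3},\qquad\|e^{it'\om}\om^{-1}z_K(t)\|_6\le K^{2\theta}.
\]
\end{proposition}

\begin{proof}
Let $\ell=K^{-1+\theta}$ and $\cN^K=\cN_K-\cN_{K/2}$. As functions of the state $Z$, define
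\[
\bar\cN^K=\frac1\ell\int_0^\ell e^{-it\om}\cN^K(\phi^\lin(t))\,dt,\qquad
\Gamma_K=\int_0^\ell\Big(1-\frac t\ell\Big)e^{-it\om}\cN^K(\phi^\lin(t))\,dt .
\]
Along any solution of $\partial_sZ=i\om Z+\tilde F$ with $\tilde F$ real, integration by parts in $t$ gives
\begin{equation}\label{nf}
\cN^K(\phi)=-(\partial_s-i\om)\Gamma_K+\bar\cN^K+D\Gamma_K[\tilde F].
\end{equation}

\emph{Step 1: estimation of $\bar\cN^K$.} We use the decomposition at scale $K$. Consider first the modes $|q|\le K/20$. Apply Lemma \ref{grad} to
\[
\frac1\ell\int_0^\ell e^{-it\jp q}\jp{\cN^K(\phi^\lin(t))-c_K(t)\phi^\lin(t),e_q}\,dt ,
\]
whose Gaussian mean vanishes by parity. Differentiate in the direction of a linear wave of unit energy and frequency $p$. For $p\le K^{1-\theta/2}$, Lemma \ref{shell} gives the bound $(p/K)^{1/2}$. For larger $p$, write $\cV_K(\phi^\lin)=\cV_K(g)+O_{L^2}(K^{1/2})$, and the same for $K/2$. Lemma \ref{alpha} then gives $(p\ell)^{-1/2}+K^{1/2}/p$. In both cases the result is $\prec K^{-\theta/4}$.

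On the modes $|q|>K/20$, replacing $\phi^\lin$ by $g$ costs $O_{L^2}(K)$, hence $O_{H^{-3/2}}(K^{-1/2})$. The covariance of $\cN^K(g)$ at time lag $t$ is bounded by $(|t|+|x|)^{-2}$ times differences of kernels $G$ at scale $K$. These differences have $L^2$ norm $O(K^{-1/2})$. So the covariance has $L^1_x$ norm $O((K|t|)^{-1/2})$, and each coefficient of the average is $\prec K^{-\theta/4}$. Altogether,
\[
\bar\cN^K=\bar c_K\Pi_K\phi+O_{H^{-3/2}}(K^{-\theta/4}),\qquad\bar c_K=\frac1\ell\int_0^\ell c_K .
\]

\emph{Step 2: estimation of $D\Gamma_K$.} Let $\La=K^{B_0}$, where $B_0$ is large in terms of $\theta$ and $m$. Take $\tilde F=-\Pi_N^2(\cN_\La(\phi)+\tilde b\Pi_\La\phi)$ with $|\tilde b|\lesssim\log\La$. Let $G_K(t)$ be the kernel of $\Pi_K\Pi_N^2\cos(t\om)\om^{-2}$. This is the covariance between $\Pi_Kg(t)$ and $g$. Moreover $\Pi_K\Pi_N^2S(t)$ has kernel $-\partial_tG_K$.

Apply Lemma \ref{force}(3) with $\cK=K\Pi_K\Pi_N^2S(t)$. By Wick's formula,
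\[
\beta=-K\partial_tB_K(t),\qquad B_K(t)=\sum_{i\ge3}\frac{q_{i+1}^2+q_{i+2}q_i}{i!}\int G_K(t,x)^i\,dx .
\]
We argue in the same way for $K/2$. The term containing $\tilde b$, the factor $e^{-it\om}-1$ and the difference $\Pi_K\phi-\Pi_{K/2}\phi$ all go into the error. We obtain
\[
D\Gamma_K[\tilde F]=-\Big[(B_K-B_{K/2})(0)-\frac1\ell\int_0^\ell(B_K-B_{K/2})\Big]\Pi_K\phi+O_{H^{-1}}(K^{-1/2+C\theta}).
\]
The terms $i\ge4$ in $B_K$ are $O(K/N)$. For $i=3$, the time average is $O(K^{-\theta/2})$ by the $L^1_x$ bound in Step 1. Thus
\begin{equation}\label{dK}
\bar\cN^K+D\Gamma_K[\tilde F]=-d_K\Pi_K\phi+O_{H^{-3/2}}(K^{-\theta/4}),
\end{equation}
with deterministic $d_K=B_K(0)-B_{K/2}(0)+O(K/N+K^{-\theta/2})$. Since $B_{N^*}(0)=b$, the numbers $b_K=b-\sum_{J>K}d_J$ equal $B_K(0)+O(1)=O(\log2K)$. In other words, the static counterterm also cancels the dynamical divergence.

\emph{Step 3: conclusion.} By Lemma \ref{force}(1), $\|\Gamma_K\|_{H^{-1}}\prec\ell K^{1/2}$. Also $\cN^K(\phi^\lin)=\cN^K(g)+O_{L^2}(K)$. So \eqref{b1} and Sobolev's inequality give $\|e^{it'\om}\om^{-1}\Gamma_K\|_6\prec K^\theta$.

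Work on the event where these bounds and \eqref{dK} hold, with a loss $K^{\theta/100}$, for all $K\ge K_0$ and all times. We use downward induction on $K$. The function $\tilde Z=Z-\sum_{J>\La}y_J$ solves $\partial_s\tilde Z=i\om\tilde Z+F_\La$. By the induction hypothesis, $\|\tilde Z-Z\|_{H^{-3/2}}\lesssim K^{-B_0\delta}$.

Apply \eqref{nf} to $\tilde Z$. Each term is a polynomial in the modes $|k|\le2K$ of $\tilde Z$. For $B_0$ large, evaluating the undifferentiated terms at $Z$ instead costs $O(K^{-10})$. Finally,
\[
F_K-F_{K/2}=-\Pi_N^2(\cN^K+d_K\Pi_K\phi+b_{K/2}P_K\phi),
\]
and the last term is $O_{H^{-3/2}}(K^{-1})$. The claim follows with $z_K(t)=\Pi_N^2[\Gamma_K(\tilde Z(t))-e^{it\om}\Gamma_K(Z(0))]$.
\end{proof}

\begin{remark}\label{trunc}
Let $R\ge\log N$, and let $\La$ be a large power of $R$. Suppose that we differentiate in time a polynomial in the modes $|k|\lesssim R^{10}$. Passing to $\tilde Z$ as in Step 3, we may replace $F$ by $F_\La$, with an error $O(R^{-10})$ after integration. We do so below without further mention. By Lemma \ref{force}(2),
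\begin{equation}\label{splitF}
F_\La(s)=-\Pi_N^2\cN(g^s(s))+F'(s),\qquad\|F'(s)\|_{H^{-1}}\prec1 .
\end{equation}
Under $\Pi_JS(t-s)$, the first term becomes $O_{L^\infty}(J^{1/2})$ and the second $O_{L^2}(1)$.
\end{remark}

\section{The linearized flow}\label{sec:lin}

Let $\la=C_0\log N$ with $C_0\ge1$. Let $\cX$ be the space of functions on $\R\times\T^3$ with spatial frequencies below $2N$ and norm
\[
\|w\|_\cX^2=\sum_k\int\big|(\la+i\tau)^2+\jp k^2\big|\,|\hat w(\tau,k)|^2\,d\tau .
\]
The retarded operator $\cR=\Pi_N^2((\la+\partial_t)^2+\om^2)^{-1}$ is bounded from the dual $\cX'$ to $\cX$. We abbreviate $\cV(\phi)$ to $\cV$.

\begin{proposition}\label{resolvent}
For every small $\ka>0$ there is $C_0$ such that, outside an event of probability $O_B((\log N)^{-B})$, all intervals $I\subset[0,1]$ satisfy
\[
\|\1_IU_N''(\phi)\|_{\cX\to\cX'}+\big\|(1+\cR\1_IU_N''(\phi))^{-1}\big\|_{\cX\to\cX}\le N^{5\ka}.
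\]
\end{proposition}

Our bounds on the blocks of $\cR\cV$ do not decay at high frequency. The gain will come from the square of this operator.

Call \emph{unit wave} of frequency $L$ a function $a=e^{i\varsigma t}e^{\pm it\om}P_La_0$ with $\|a_0\|_{H^{1/2}}\le1$. If $\|w\|_\cX\le1$, then by Fourier inversion and the Cauchy--Schwarz inequality $P_Lw$ is a superposition of unit waves, of total mass
\begin{equation}\label{transfer}
\lesssim\Big(\int\frac{L\,d\varsigma}{(\la+|\varsigma|)(\la+L+|\varsigma|)}\Big)^{1/2}\lesssim\min\big(\log2L,\ L/\la\big)^{1/2}.
\end{equation}
At scale $R\ge\max(L,\la)$ we may discard $|\varsigma|>R^{20}$, because $\|\Pi_{CR}\cV\|_\infty\prec R^3$ by Lemma \ref{shell}.

\subsection{Analysis of one potential}

\begin{lemma}\label{window}
Let $R\ge\la$, $L\le K\le\min(R,N^*)$ and $p_L=L^{1-\theta/2}$. Let $a,a'$ be unit waves of frequencies $L,K$, with modulations at most $R^{20}$. At scale $R$, uniformly in $a$, $a'$ and $I\subset[0,1]$:
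\begin{align}
\|P_p(\phi a)\|_{L^2([0,1]\times\T^3)}&\prec p^{-\theta/2}&&(p\lesssim p_L),\label{w1}\\
\int_I\!\int(\cV-\cV_J(\phi))\,aa'&\prec L^{-\theta/2}(K/J)^{1/8}+K^{-1/3}&&(J\ge2^{10}K),\label{w2}\\
\int_I\!\int\big[\cV aa'-q_4\Pi_{p_L}(\phi a)\,\Pi_{p_L}(\phi a')\big]&\prec L^{-\theta/2}.\label{w3}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{stri}, any potential $A$ satisfies
\begin{equation}\label{det}
\int_I\!\int Aaa'\prec\min\Big((L/K)^{1/2}\|A\|_{L^\infty L^2},\ K^{-1/3}\|A\|_{L^\infty L^3},\ L^{-1/6}K^{-1/2}\|A\|_{L^\infty L^6}\Big).
\end{equation}
Only the frequencies $\lesssim K$ of $A$ matter. On these, $\sum_{J>R^{10}}V^J$ is bounded by Lemma \ref{shell}, so it contributes $\prec K^{-1/3}$.

Let $\cW$ be either $\cV_J$ with $J=2^{10}K$, or a shell $V^J$ with $2^{10}K<J\le R^{10}$. Cut $[0,1]$ into windows of length $\ell=L^{-1+\theta}(K/J)^{3/4}$. On the window starting at $s_0$,
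\begin{equation}\label{koop}
\cW(\phi(t))=\cW(\phi^{s_0}(t))+\int_{s_0}^tD\cW(\phi^s(t))[S(t-s)F(s)]\,ds .
\end{equation}

\emph{Step 1: the integral in \eqref{koop}.} It suffices to treat the integrand $\cT_J(\phi^s)\,\Pi_JS(t-s)F$. The contributions of $F'$ and of $h^s$ are $O_{L^2}(J^{1/2})$. By \eqref{det} they give $\ell(JL/K)^{1/2}=L^{-1/2+\theta}(K/J)^{1/4}$. The remaining term is Gaussian. It is a sum of products
\[
c\,\wick{\ga^i}\ \Pi_J\Pi_N^2S(t-s)\wick{g^{i'}},\qquad i\ge1,\quad i'\ge3,\quad|c|\lesssim J^{(1-i)/2}\La^{(3-i')/2},
\]
where $\ga=\Pi_Jg^s(t)$ and $g=g^s(s)$.

Put $\tau=t-s+J^{-1}$. By \eqref{G} and \eqref{nu}, the term with $j\ge1$ contractions between the two factors has pointwise variance
\[
\prec J^{1-j}\La^{3-i'}\tau^{2-2j}\,\tau^{-\min(i'-j,2)}\La^{(i'-j-2)_+}\lesssim\tau^{-2}.
\]
Its integral in $s$ is $O_{L^\infty}(1)$, which is acceptable.

Let $A$ be the term without contractions. The variance of a Wick product is at most a constant times that of the product of independent copies. The covariance of $\La^{(3-i')/2}\wick{g^{i'}}$ is $\prec$ that of white noise. So Lemma \ref{alpha}, in degree $i+1$, gives $\|\cA_K(Aa)\|\prec(\ell/L)^{1/2}$ on the window, for each \emph{fixed} unit wave $a$.

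To make this uniform in $a$, note that by \eqref{cone} the operator $O:a(s)\mapsto e^{\mp is\om}\cA_K(Aa)$ has a kernel which is negligible beyond the distance $d=C\ell+R^\ep/L$. Hence $\|O\|_{L^2\to L^2}\lesssim d^{3/2}\sup_y\|O\delta_y\|_2$, up to a negligible error. As $\|P_L\delta_y\|_2\sim L^{3/2}$, uniformity costs a factor $(dL)^{3/2}\prec L^{3\theta/2}$. After integration over $s\in[0,1]$ we obtain $L^{-1+2\theta}(K/J)^{3/8}$.

\emph{Step 2: removing $h^{s_0}$.} If $J=2^{10}K$, then $\cW(g+h)-\cW(g)=O_{L^6}(K^{1/2})$. This contributes $L^{-1/6}$.

For a shell, the terms of order two and higher in $h$ are $O_{L^3}(1)$. In the linear terms, a frequency $D\gg K$ of $h$ must meet a frequency $\sim D$ of $\cT_J(g)$ or $\cT_{J/2}(g)$. The product is $O_{L^3}(1)$ by \eqref{b2} and \eqref{b3}. For the frequencies $\lesssim K$ of $h$, the terms containing $q_4$ cancel between $J$ and $J/2$. The others are $O_{L^6}(K^{3/2}/J)$ by Lemma \ref{block}. By \eqref{det} the total is $\prec K^{-1/3}+L^{-1/6}K/J$.

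\emph{Step 3: the Gaussian potential.} We apply Lemmas \ref{alpha} and \ref{fock} on each window, and multiply by the number $O(1/\ell)$ of windows. A monomial of degree $i\ge4$ has coefficient $O(J^{1-i/2})$. It contributes
\[
\prec(L\ell)^{-1/2}(K/J)^{1/2}+(J\ell)^{-1/2}\lesssim L^{-\theta/2}(K/J)^{1/8}.
\]
In the quadratic part of a shell, both factors may be localized at frequency $J$. The last two bounds of Lemma \ref{alpha} then give the same result. This proves \eqref{w2}.

It remains to treat $\frac12q_4\wick{\ga^2}$, where $\ga=\Pi_Jg^{s_0}$ and $J=2^{10}K$. With $\Pi=\Pi_{p_L}$,
\[
\wick{\ga^2}-2\ga\Pi^2\ga=(\ga^+)^2+(\ga^-)^2+2\ga^+(1-\Pi^2)\ga^--2\big(\ga^+\Pi^2\ga^++\ga^-\Pi^2\ga^-+\ga^-\Pi^2\ga^+\big).
\]
The first two terms contribute $(L\ell)^{-1/2}$ and the third $(p_L\ell)^{-1}$. For $p\lesssim p_L$, a direct computation gives $\E\|\Pi_p(\ga a)\|_{L^2}^2\lesssim\ell(p/L)^3$ on a window. Each of the last three terms contains this factor or its analogue for $a'$, and its other factor is $O(\ell^{1/2})$. They contribute $(p_L/L)^{3/2}$. All these bounds are $O(L^{-\theta/2})$.

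\emph{Step 4: returning to $\phi$.} Let $p\lesssim p_L$. In $\Pi_p(\phi a)$ only the frequencies $\lesssim L$ of $\phi$ matter. On windows of any length $\ell$, Remark \ref{trunc} gives for these frequencies
\[
\phi-\ga=h^{s_0}+O_{L^\infty}(\ell L^{1/2})+O_{L^2}(\ell).
\]
Multiply by $a$ and apply $\Pi_p$. In $L^2([0,1]\times\T^3)$, the first two terms give $L^{-1/6}+\ell$. The last gives $\ell\min(L^{1/2},p^{3/2}L^{-1/2})\le\ell p^{3/4}$, by \eqref{stri} or by Bernstein's inequality. The same holds for $a'$. With $p=p_L$ we obtain \eqref{w3}.

For \eqref{w1} take $\ell=p^{-1+\theta}$. On each window, Lemmas \ref{alpha} and \ref{fock} give $\|P_p(\ga a)\|_{L^2}\prec p^{-1/2}+\ell^{1/2}(p/L)^{3/2}$. Summing the squares over the windows concludes the proof.
\end{proof}

As a consequence, for $R\ge\la$,
\begin{equation}\label{one}
\|\Pi_R\1_I\cV\Pi_R\|_{\cX\to\cX'}\prec\la^{-\theta/4}.
\end{equation}
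Indeed, consider a block with frequencies $L\le K$. If $L\le\la^{1/2}$, use \eqref{w1}, \eqref{w3} and the gain in \eqref{transfer}. Otherwise use \eqref{w3} together with
\[
\|\Pi_{p_L}(\phi P_Lw)\|_{L^2([0,1]\times\T^3)}\prec L^{1/2}\|P_Lw\|_{L^2}\lesssim\la^{-1/2}\|w\|_\cX,
\]
and the same bound at frequency $K$.

\subsection{Analysis of two consecutive potentials}

\begin{lemma}\label{loop}
There is $c_0>0$ with the following property. Let $\la\le K\le N^*$, and let $\chi_K=P_KP_{K'}$ with $K'\sim K$. At scale $K$, uniformly in $I\subset[0,1]$,
\[
\big\|\Pi_{K^2}\1_I\cV\,\chi_K\cR\,\1_I\cV\Pi_{K^2}-M_K\big\|_{\cX\to\cX'}\prec K^{-c_0}.
\]
Here $M_K$ acts only on spatial frequencies below $K^{1/2}$, and $\|M_K\|_{L^2\to L^2}\lesssim\log K$.
\end{lemma}

\begin{proof}
Choose $\theta\gg\eta_1\gg\eta_2\gg\eta_3>0$, and dyadic numbers $D\sim K^{\eta_1}$ and $J\sim K^{1+\eta_2}$. Let $\|A\|_K$ be the $\cX'$ norm of the part of $A$ with frequencies $\sim K$. Then
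\begin{equation}\label{L2K}
\|A\|_K\lesssim K^{-1/2}\|A\|_{L^2}.
\end{equation}
Write $A\equiv A'$ if $\|A-A'\|_K\prec K^{-c}$ for some fixed $c>0$.

Call $f$ \emph{$\eta$-slow} if it is supported in $-\frac12\le t\le\frac32$, has spatial frequencies $\lesssim K^\eta$, and its Fourier coefficients have total variation $\prec K^\eta$ in time. Such an $f$ is a superposition, of mass $\prec K^{C\eta}$, of functions $\1_{I'}e_q$ with $I'$ an interval. So estimates for these functions extend to all slow functions.

Put $\psi=\phi^0=g+h$ and $\ga=\Pi_Jg$. Let $E$ be $\Pi_{K^{\eta_3}}$ composed with the projection on time frequencies $|\tau|\le K^{2\eta_3}$. We first show that, for $\|w\|_\cX\le1$ with frequencies $\lesssim K^2$,
\begin{equation}\label{reduce}
\1_I\cV w\equiv\cV_J(g)f_2+\ga f_1,\qquad f_2=\1_IEw,
\end{equation}
where $f_1$ is $C\eta_1$-slow.

\emph{Step 1: reduction to slow functions.} By \eqref{transfer}, the part $(\Pi_{K^{\eta_3}}-E)w$ is a superposition of unit waves of mass $\prec K^{-\eta_3/2}$. To the higher spatial frequencies we apply \eqref{w3}, and then \eqref{w1} to lower the cut-off $p_L$. This gives
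\[
\1_I\cV w\equiv\cV f_2+\phi f,
\]
where $f$ is supported in $I$, has spatial frequencies at most $K^{\eta_3}$, and $\|f\|_{L^2}\prec1$. By Proposition \ref{average}, the frequencies $\sim K$ of $\phi-\psi$ are $O_{L^\infty L^2}(K^{1/2-\delta})$. So $\phi f\equiv\psi f$ by \eqref{L2K}.

The part of $\psi$ in any shell $n\le\jp k\le n+1$ is $O_{L^2}(1)$. The definition of $\cX'$ therefore gives, for $|q|\lesssim K^{\eta_3}$,
\[
\|\psi f_0(t)e_q\|_K^2\prec\jp q\int\big(\jp\tau^{-1}+K^{-1}\big)|\hat f_0(\tau)|^2d\tau .
\]
Thus we may mollify $f$ in time at scale $K^{-10\eta_3}$. It becomes $C\eta_3$-slow, and then $\psi f\equiv\ga f$.

\emph{Step 2: freezing the data at time zero.} By \eqref{w2}, $\cV f_2\equiv\cV_J(\phi)f_2$. Put $\Xi_s(t)=(1-\Pi_D)\phi^s(t)+\Pi_D\phi(t)$, so that $\Xi_t(t)=\phi(t)$. By Proposition \ref{average} and Remark \ref{trunc},
\[
\Pi_J\partial_s\Xi_s=\Pi_J(1-\Pi_D)S(t-s)F(s)=\xi_s+\partial_s\zeta_s .
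\]
Here $\xi_s$ and $\zeta_s$ are the linear waves generated by the terms $f$ and $z$ of the shells $\gtrsim D$. They satisfy $\zeta_0=0$ and
\[
\|\xi_s\|_{H^{-1/2}}\lesssim D^{-\delta},\quad\|\xi_s\|_2\lesssim J^{1/2-\delta},\quad\|\zeta_s\|_2\lesssim D^{-1/3},\quad\|\zeta_s\|_6\lesssim K^{8\theta}.
\]
In the last bound we used Bernstein's inequality for the shells above $K^4$. Integrating by parts in $s$,
\[
\cV_J(\phi)-\cV_J(\Xi_0)=\int_0^t\cT_J(\Xi_s)\xi_s\,ds+\cT_J(\phi)\zeta_t-\int_0^t\wick{Q^{(4)}(\Pi_J\Xi_s)}\,(\Pi_J\partial_s\Xi_s)\,\zeta_s\,ds .
\]
The last two terms are $O_{L^2}(J^{1/2}D^{-1/3}+J^{1/3}K^{8\theta})$. To see this, split $F$ as in \eqref{splitF} and put the wave generated by $F'$ in $L^6_tL^3$. In the first term, replacing $\Xi_s$ by $g^s$ costs $O_{L^2}(D^{1/2}J^{1/2-\delta})$, since $\|\Xi_s-g^s\|_{L^2_tL^\infty}\prec D^{1/2}$ on the relevant frequencies. By \eqref{L2K} these errors are acceptable.

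Now let $\xi$ be a linear wave of frequency $p\in[D,2J]$, normalized in $H^{-1/2}$. It is $p$ times a sum of unit waves. For $|q|\lesssim K^{\eta_3}$, Lemmas \ref{alpha} and \ref{fock} give, uniformly in $\xi$,
\[
\|\cT_J(g^s)\,\xi\,\1_{I'}e_q\|_K\prec p\big(p^{-1}+K^{-1}+(pJ)^{-1/2}\big)\lesssim J/K .
\]
For the linear part of $\cT_J$ we used the bound on $\alpha_1$ for high-frequency inputs. The first term therefore contributes $\prec K^{\eta_2+C\eta_3}D^{-\delta}$. Hence $\cV_J(\phi)f_2\equiv\cV_J(\Xi_0)f_2$.

Finally, $\Xi_0=g+(1-\Pi_D)h+\Pi_D(\phi-g)$ on the relevant frequencies. So
\[
\cV_J(\Xi_0)=\cV_J(g)+\cT_J(g)\Pi_D(\phi-g)+O_{L^2}(J^{1/2}D^{-1/2}+D).
\]
The function $f_2\Pi_D(\phi-g)$ is $C\eta_1$-slow. By Lemma \ref{alpha}, for $\eta$-slow $f$,
\begin{equation}\label{slow}
\|\ga f\|_K+\|\cV_J(g)f\|_K\prec K^{C\eta},\qquad\|(\cT_J(g)-q_4\ga)f\|_K\prec K^{-1/2+C\eta}.
\end{equation}
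This proves \eqref{reduce}.

\emph{Step 3: Gaussian bilinear forms.} By \eqref{one}, both sides of \eqref{reduce} have norm $\|\cdot\|_K\prec1$. Put $A_1=\ga$ and $A_2=\cV_J(g)$. We are left with the forms
\[
Z_{ij}(f,f')=\int A_if\cdot\chi_K\cR(A_jf')
\]
for $\eta$-slow $f,f'$.

The mean of $Z_{12}$ and $Z_{21}$ vanishes by parity. The mean of $Z_{22}$ is a convolution form. By \eqref{G} and \eqref{cone}, its kernel has $L^1$ norm
\[
\lesssim\int_0^2(t+K^{-1})^{-1}dt\lesssim\log K .
\]
Composed on both sides with $\1_IE$, it defines $M_K$.

On the mode $q$, the mean of $Z_{11}$ has the time kernel
\[
\frac{\1_{t>0}e^{-\la t}}2\sum_kw_{k,q}\big[\sin t(\jp{k+q}+\jp k)+\sin t(\jp{k+q}-\jp k)\big],
\]
where $w_{k,q}=O(K^{-3})$ is smooth and supported in $|k|\sim K$. In the first term, integration by parts in time gains $1/K$. The second sine is odd under $k\mapsto-k-q$, while $w_{k,q}$ is even up to $O(|q|K^{-4})$. Hence $\E Z_{11}\prec K^{-1+C\eta}$.

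For the fluctuations we use the Gaussian Poincar\'e inequality. Let $\xi$ be a linear wave of unit energy. Since $\|\xi f\|_K\prec K^{-1/2+C\eta}$, the bound \eqref{slow} gives $Z_{11}\prec K^{-1/2+C\eta}$.

The derivative of $A_2f$ in the direction $\xi$ is $\cT_J(g)f\Pi_J\xi$. Split $\xi$ at a frequency $K^\nu$, with $\nu\gg\eta,\eta_2$. By \eqref{L2K}, the high part has norm $\prec K^{-\nu/2}$. For the low part $\xi f$ is $C\nu$-slow, and \eqref{slow} lets us replace $\cT_J(g)$ by $q_4\ga$. So the derivative of $Z_{21}$ is $\prec K^{-\nu/3}+K^{-1/2+C\nu}$. A small fixed $\nu$ gives $Z_{21},Z_{12}\prec K^{-c_1}$ for all small $\eta$. Repeating the argument with a much smaller $\nu$ gives $Z_{22}-\E Z_{22}\prec K^{-c_2}$ for all small $\eta$. We take $\eta_1$ small enough for these bounds to apply.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition \ref{resolvent}]
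Let $\ep\ll\ka\ll\min(c_0,\theta)$. Work on the event where \eqref{one} and Lemma \ref{loop} hold at all dyadic scales above $\la$, with $\ep$ as the exponent of the loss. Let $\cX^s$ have the norm $\|(1+\om/\la)^sw\|_\cX$. Split
\[
\cR\1_I\cV=T_++T_-,\qquad T_+=\sum_{K\ge L}P_K\cR\1_I\cV P_L .
\]
By \eqref{one}, the maps $T_+:\cX^{-\ka}\to\cX^{-2\ka}$ and $T_-:\cX^{2\ka}\to\cX^\ka$ have norm $o(1)$.

Consider a block of a product of two such operators. Let $K$ be its intermediate frequency and $R$ its largest frequency. We may assume $c_0\le\theta/2$. If $R\le K^2$, the block is $O((K+\la)^{-c_0/2})$ apart from the term $M_K$. This is Lemma \ref{loop} for $K\ge\la$, and \eqref{one} for $K<\la$. If $R>K^2$, the block is $O(\la^{-\theta/2}(R+\la)^{2\ep})$. That case occurs only in $T_\pm^2$, where the weights gain $O(\la^\ka R^{-\ka/2})$.

The terms $M_K$ do not occur in $T_\pm^2$, because they live at low frequency. So $T_+^2$ on $\cX^{-\ka}$ and $T_-^2$ on $\cX^{2\ka}$ have norm $o(1)$. The identity $(1+T_\pm)^{-1}=(1-T_\pm)(1-T_\pm^2)^{-1}$ now shows that
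\[
\|(1+T_+)^{-1}\|_{\cX^{-\ka}\to\cX^{-2\ka}}+\|(1+T_-)^{-1}\|_{\cX^{2\ka}\to\cX^\ka}\lesssim1 .
\]
Since $\|w\|_{L^2}\lesssim\la^{-1}\|w\|_{\cX^{-2\ka}}$, we also have
\[
\|T_-T_+-b\cR\1_I\|_{\cX^{-2\ka}\to\cX^{2\ka}}\lesssim o(1)+\la^{-2}\Big(|b|+\sum_{K\le N^*}\log K\Big)\lesssim o(1)+C_0^{-2}.
\]
Finally,
\[
1+\cR\1_IU_N''=(1+T_-)(1+T_+)-(T_-T_+-b\cR\1_I).
\]
For $C_0$ large, its inverse is therefore bounded from $\cX^{2\ka}$ to $\cX^{-2\ka}$. Removing the weights costs $N^{4\ka}$. The bound on $\1_IU_N''$ follows from \eqref{one}.
\end{proof}

\section{Comparison of flows: proof of Theorem \ref{main}, part $(ii)$}\label{sec:comp}

Fix a small $\ka$, and then $T\in(0,1)$ such that $e^{\la T}\le N^\ka$. Constants $C$ in exponents do not depend on $\ka$. Let $\Phi$ be a smooth function of finitely many Fourier coefficients, bounded together with its gradient. Let $0\le t\le T/2$ and $\ep_N=(\log N)^{-2}$. Gradients are measured in $H^{-1/2}\times H^{1/2}$, the dual of $H^{1/2}\times H^{-1/2}$.

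\begin{lemma}\label{smooth}
There is a function $G$ with $|G|\le\|\Phi\|_\infty$ such that $G_s=G\circ\Psi^N_{-s}$ satisfies
\[
\|G_t-\Phi\|_{L^2(\mu_N)}\lesssim\ep_N,\qquad|\partial_sG_s|\lesssim N^\ka .
\]
For $0\le s\le t$, the function $G_s$ vanishes where $\|\Pi_Nu\|_\infty>N$. Its gradient is $O(N^C)$ everywhere and $O(N^{C\ka})$ in $L^4(\mu_N)$.
\end{lemma}

\begin{proof}
Let $\mathcal S$ be the supremum over $I\subset[0,T]$ of the left side in Proposition \ref{resolvent}. Let
\[
\mathcal S'=\sup_{[0,T]}\big(\|\cT(\phi)\|_{C^{-1/2}}+N^{-1/2}\|\phi\|_\infty\big).
\]
Both are locally Lipschitz functions of the data. We have $\mathcal S'\prec1$, because $\cT(\phi)=\cT(g)+O_{L^6}(1)$.

Suppose that $\mathcal S\le2N^{5\ka}$. Consider a solution $\delta u$ of the linearized equation with unit data in $H^{1/2}\times H^{-1/2}$ at a time $s\in[0,T]$. By Duhamel's formula, $e^{-\la t'}\Pi_N\delta u(t')$ agrees on $[s,T]$ with a function of $\cX$ norm at most $N^{C\ka}$. Testing Duhamel's formula against linear waves bounds the linearized flow on $H^{1/2}\times H^{-1/2}$ by $N^{C\ka}$. This flow is symplectic, so its inverse has the same norm.

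In a product of three waves, put the one of highest frequency in $L^2$ and the others in $L^4_{t,x}$. By \eqref{stri} and \eqref{transfer},
\[
\Big|\int_I\!\int\cT(\phi)w_1w_2w_3\Big|\lesssim N^\ka\mathcal S'\prod_i\|w_i\|_\cX .
\]
The resolvent identity then gives $\|\nabla\mathcal S\|\lesssim N^{C\ka}\mathcal S'$. If also $\mathcal S'\le2N^\ka$, then $\|\nabla\mathcal S'\|\lesssim N^C$.

Let $\vartheta$ be smooth with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
\[
\tilde G=\vartheta(N^{-5\ka}\mathcal S)\,\vartheta(N^{-\ka}\mathcal S')\,\Phi\circ\Psi^N_t .
\]
The gradient of the second factor is supported on an event of probability $O(N^{-B})$. Define $G$ as a smooth average of $\tilde G\circ\Psi^N_{-s}$ over $0\le s\le N^{-\ka}$. The bounds on derivatives follow. So does the approximation of $\Phi$, by Proposition \ref{resolvent} and because \eqref{acc} gives $\|\Phi\circ\Psi^N_s-\Phi\|_{L^2}\lesssim|s|\sqrt{\log N}$.
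\end{proof}

We now compare two systems. System 1 is \eqref{eq} with cut-off $N_1=N$. System 2 is \eqref{cubic} with a cut-off $N_2\in[N,N^{1.1}]$. Let $M=N^{3/5}$, let $x$ denote the modes $|k|\le M$ of $(u,v)$, and let $\nu_i$ be the law of $x$ in system $i$. By Proposition \ref{compare}, for $i=1,2$,
\begin{equation}\label{nu12}
\Big|\int X\,d(\nu_1-\nu_2)\Big|\lesssim N^{-1/11}\int|X|\,d\nu_i+N^{-B}\|X\|_\infty .
\end{equation}
Let $G^i_s$ be given by Lemma \ref{smooth}, and put $f^i_s=\E_i[G^i_s\,|\,x]$.

\begin{proposition}\label{two}
One has $\|G^i_0-f_0^i\|_{L^2}\lesssim\ep_N$ in system $i$, and $\|f^1_0-f^2_0\|_{L^2(\nu_1)}^2\lesssim\ep_N$.
\end{proposition}

\begin{proof}
We have $U_{N_i}''\ge-CN_i$ and $N_i\ll M^2$. So the Hessian of the Hamiltonian $H_i$ in the modes $|k|>M$ of $u$ is at least $\om^2/2$. The Brascamp--Lieb inequality \cite{BL} gives, with $P_{>M}$ the projection on these modes,
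\begin{equation}\label{BLi}
\operatorname{Var}_i(X|x)\lesssim\E_i\big[\|P_{>M}\partial_uX\|_{H^{-1}}^2+\|P_{>M}\partial_vX\|_2^2\,\big|\,x\big].
\end{equation}
Thus $\operatorname{Var}_i(G^i_s|x)\lesssim M^{-1}\E_i[\|\nabla G^i_s\|^2|x]$. This proves the first claim.

Differentiating the conditional expectation, we find
\[
\partial_vf^i=\E_i[\partial_vG^i|x],\qquad\partial_uf^i=\E_i[\partial_uG^i|x]-c^i,\qquad\jp{c^i,a}=\operatorname{Cov}_i\big(G^i,\jp{U_{N_i}'(\phi),a}\,\big|\,x\big),
\]
for $a$ with frequencies at most $M$. We have $U_{N_i}''(\phi)=\cV(g)+O_{L^6}(N_i^{1/2})$. Hence $\|\Pi_pU_{N_i}''(\phi)\|_6\prec p$ for $p\gtrsim M$, and
\[
\|P_{>M}(U_{N_i}''a)\|_{H^{-1}}\prec\|a\|_3\lesssim\|a\|_{H^{1/2}}.
\]
Apply \eqref{BLi} to both entries of the covariance. It follows that $\|c^i\|_{H^{-1/2}}$ is $O(M^{-1/2}N^{C\ka})$ in $L^2(\nu_i)$. Consequently $\|\nabla f^i\|$ is $O(N^{C\ka})$ in $L^2(\nu_i)$.

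Both quantities are also $O(N^C)$ everywhere. Indeed, they vanish when the low modes of $u$ exceed $N$ in $L^2$. Otherwise, uniform convexity bounds the conditional moments of the high modes polynomially. So by \eqref{nu12} the $L^2$ bounds hold for both measures.

Let $\{X,X'\}=\jp{\partial_uX,\partial_vX'}-\jp{\partial_vX,\partial_uX'}$. Integration by parts gives the KMS identity
\[
\E_i\big[X'\{X,H_i\}\big]=\E_i\{X,X'\},
\]
whose right side does not contain the Hamiltonian. Since $\partial_sG^i_s=-\{G^i_s,H_i\}$,
\begin{align*}
\int f^2\partial_sf^1\,d\nu_1&=-\int\big(\{f^1,f^2\}+\jp{c^1,\partial_vf^2}\big)\,d\nu_1,\\
\int f^1\partial_sf^2\,d\nu_2&=-\int\big(\{f^2,f^1\}+\jp{c^2,\partial_vf^1}\big)\,d\nu_2 .
\end{align*}
Use \eqref{nu12} to replace $\nu_2$ by $\nu_1$ in the second identity, and add. The brackets cancel. For $\ka$ small we obtain
\[
\Big|\frac d{ds}\int f^1_sf^2_s\,d\nu_1\Big|\lesssim N^{C\ka}\big(N^{-1/11}+M^{-1/2}\big)\lesssim N^{-1/20}.
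\]
At $s=t$ the integral equals $\int\Phi^2d\nu_1+O(\ep_N)$, so the same is true at $s=0$. On the other hand, invariance and \eqref{nu12} give $\|f_0^i\|^2_{L^2(\nu_1)}\le\int\Phi^2d\nu_1+O(\ep_N)$. Expanding $\|f_0^1-f_0^2\|^2$ concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}$(ii)$]
Let $\Phi_N$ be the conditional expectation of $\Phi\circ\Psi_t^N$ given the modes $|k|\le N^{3/5}$. Let $\Phi_N^{\rm c}$ be the same object for \eqref{cubic}. Proposition \ref{two} and part $(i)$ give, for $N\le N'\le N^{1.1}$,
\[
\|\Phi\circ\Psi_t^N-\Phi_N\|_{L^2(\mu_N)}+\|\Phi_N-\Phi^{\rm c}_{N'}\|_{L^2(\mu)}\lesssim(\log N)^{-1}.
\]
This applies in particular when \eqref{eq} is itself cubic. The errors are summable along the sequence $N^{1.1^j}$, so $\Phi_N^{\rm c}$ converges in $L^2(\mu)$. Then $\Phi_N$ has the same limit $\Phi_\infty$, which depends on $V$ only through $a_2$.

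Approximate $\Phi_\infty$ in $L^2(\mu)$ by bounded continuous functions of finitely many modes. Using $(i)$ again, we get $\Phi(\Psi_t^NX_N)\to\Phi_\infty(X)$ in probability, for every coupling as in the statement. Take for $\Phi$ the arctangent of the real or imaginary part of a Fourier coefficient. Together with the tightness given by \eqref{mom}, this shows that $\Pi_N\Psi^N_tX_N$ converges in probability in $\mathcal H$ to a measurable function $\Psi_t(X)$. By invariance of $\mu_N$, the limit has law $\mu$.

The pair $(\Psi_t^NX_N,\Psi_tX)$ is again an admissible coupling. Iteration and time reversal therefore give convergence for all $t\in\R$, together with the group law.

Finally, $\partial_tu$ is a white noise at each time. With \eqref{mom}, this gives
\[
\big(\E\|P_K(\phi(t)-\phi(s))\|_2^p\big)^{1/p}\lesssim_{p,\ep}K^{1/2+\ep}\min(1,K|t-s|).
\]
By Kolmogorov's criterion, the first components are tight in $C([-T',T'];H^{-1/2-\ep_0})$ for every $T'>0$. Since they converge in probability at each time, they converge in probability in this space.
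\end{proof}

\end{document}
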